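\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BdDiff}{\mathrm{BDiff}^{\delta}}
\newcommand{\Bun}{\mathrm{Bun}_{\partial}}
\newcommand{\Af}{\mathrm{Af}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Arf}{\mathrm{Arf}}
\newcommand{\Cotor}{\mathrm{Cotor}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
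\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\hq}{/\!\!/}

\title{The optimal stable range for flat manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$. We prove that the integral homology of the diffeomorphism group of $\#_g S^n\times S^n\setminus \mathrm{int}(D^{2n})$, made discrete, stabilizes in a range of slope $2/3$, and that neither the slope nor the constant term of this range can be improved. The obstruction is $2$-primary: once $2$ is inverted, the homology is stable in all degrees less than $g$. The same results hold for the groups with the $C^\infty$-topology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statements of the main results}
Throughout the paper $n\geq 3$, and $W_{g,1}$ is the complement of an open disc in $\#_gS^n\times S^n$. We write $\Diff(W,\partial)$ for the topological group of smooth diffeomorphisms of $W$ that are the identity near the boundary. A superscript $\delta$ means that the group is made discrete.

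Nariman \cite{Na} proved that the stabilization map
\[
H_k(\BdDiff(W_{g,1},\partial);A)\longrightarrow H_k(\BdDiff(W_{g+1,1},\partial);A)
\]
with $A=\bZ$ is onto for $k\leq (g-2)/2$ and bijective for $k<(g-2)/2$. Our aim is to find the best linear range for this map.

\begin{thm}\label{main}
For every $n\geq 3$ the stabilization map is
\begin{enumerate}
\item[(i)] onto for $3k\leq 2g-1$ and bijective for $3k\leq 2g-4$, if $A=\bZ$;
\item[(ii)] onto for $3k\leq 2g+1$ and bijective for $3k\leq 2g-2$, if $A=\bZ$ and $n=3,7$;
\item[(iii)] onto for $k\leq g$ and bijective for $k\leq g-1$, if $A=\bZ[\frac12]$.
\end{enumerate}
\end{thm}

Parts (i) and (ii) say that the relative group
\begin{equation}\label{rel}
H_d(\BdDiff(W_{g,1},\partial),\BdDiff(W_{g-1,1},\partial);\bZ)
\end{equation}
vanishes for $3d<2g-2$, and for $3d<2g$ if $n=3,7$. The second theorem shows that this is sharp in every dimension.

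\begin{thm}\label{sharp}
Let $m\geq 0$. If $n=3,7$, the group \eqref{rel} is nonzero for $(g,d)=(3m+3,2m+2)$. If $n\neq 3,7$, it is nonzero whenever
\[
(g,d)-(12m,8m)\in\{(2,1),(3,2),(4,2),(5,3),(7,4),(12,8)\}.
\]
In particular it is nonzero at infinitely many points of the line $3d=2g$ in the first case, and of the line $3d=2g-2$ in the second.
\end{thm}

\begin{thm}\label{top}
Theorems \ref{main} and \ref{sharp} also hold with $\BDiff$ in place of $\BdDiff$.
\end{thm}

\begin{rem}
For the discrete groups we know of no earlier range of slope greater than $1/2$. For the topologized groups, slope $1/2$ is due to Galatius and Randal-Williams \cite{GRW}. Sierra \cite[Theorem A]{Si} improved this for odd $n$. He obtained the range (ii) for $n=3,7$, slope $2/3$ over $\bZ[\frac12]$ for the other odd $n$, and slope $\frac{3n-6}{3n-5}$ over $\bQ$. He suggested the conjecture that the rational slope is at least $1$, and Theorem \ref{top} confirms it. For odd $n\neq 3,7$ he also showed that the optimal integral slope is either $1/2$ or at least $2/3$ \cite[Theorem B]{Si}. By Theorem \ref{top} it equals $2/3$. The Hopf algebra $A(1)_*$ behind the pattern in Theorem \ref{sharp} was found earlier by Wang \cite{Wang} for general linear groups. The analogue of (iii) for those groups is due to Bernard, Miller and Sroka \cite{BMS}.
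\end{rem}

\begin{rem}
We do not know whether the slope in (iii) is optimal. For the genera missing from Theorem \ref{sharp}, we do not determine the first degree in which \eqref{rel} is nonzero.
\end{rem}

\subsection{Applications}
The stable homology is identified in \cite[Theorem 1.4]{Na} with that of an infinite loop space $\Omega_0^\infty\mathbf{MT}\nu^n$ built from Haefliger's classifying space. The computations for this space in \cite[Sections 5 and 6]{Na} now apply in smaller genus, and give the following.

\begin{cor}
The map $\BdDiff(W_{g,1},\partial)\to\Omega_0^\infty\mathbf{MT}\nu^n$ is onto, respectively bijective, on homology in the ranges of Theorem \ref{main}. For an odd prime $p$, the map
\[
H^k(\BDiff(W_{g,1},\partial);\bF_p)\to H^k(\BdDiff(W_{g,1},\partial);\bF_p)
\]
is injective for $k<g$. For $g\geq 2n+1$, the secondary classes of foliations give a surjection $H_{2n+1}(\BdDiff(W_{g,1},\partial);\bQ)\to\bR^3$.
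\end{cor}

\subsection*{Outline of the paper}
In Section \ref{maps} we assemble the classifying spaces into a graded algebra $R$, following the point of view of \cite{GKRW1}. In Section \ref{complexes} we show that two complexes of isotropic vectors are Cohen--Macaulay. In Section \ref{resolution} we realize them by embedded handles and obtain two resolutions of $R$-modules. In Section \ref{proof} we use these to control the bar construction of $R$ and prove the theorems. The argument at the prime $2$ needs two identities for quadratic spaces over $\bF_2$, which we prove in Section \ref{relations}.

\section{Stabilization maps and a graded algebra}\label{maps}

Fix a fibration $\theta:B\to \mathrm{BGL}^+_{2n}(\bR)$ with $(2n+1)$-connected fiber. Let $W$ be a compact oriented $2n$-manifold with a $\theta$-structure near its boundary. The space $\Bun(W)$ of extensions of this structure over $W$ is simply connected. Hence
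\[
\cM(W)=\Bun(W)\hq\Diff(W,\partial)
\]
is connected, with fundamental group $\pi_0\Diff(W,\partial)$.

If $\theta$ is the identity, then $\cM(W)\simeq\BDiff(W,\partial)$. If $\theta$ is the $(2n+2)$-connected map $\nu:\mathrm{BS}\Gamma_{2n}\to \mathrm{BGL}^+_{2n}(\bR)$, the Mather--Thurston theorem gives isomorphisms $H_*(\BdDiff(W_{g,1},\partial);\bZ)\cong H_*(\cM(W_{g,1});\bZ)$ that commute with stabilization \cite[Sections 2 and 5.2]{Na}.

Let $W_1=[0,1]^{2n}\#(S^n\times S^n)$, and let $W_g\cong W_{g,1}$ be $g$ copies of $W_1$ placed side by side. Near the boundary we use a translation invariant $\theta$-structure of $\bR^{2n}$. Put $R_0=*$ and $R_g=\cM(W_g)$ for $g\geq 1$. With a product preserving model of homotopy quotients, juxtaposition makes $R=\coprod R_g$ a graded monoid. It is equivalent to the underlying $E_1$-algebra of an $E_{2n}$-algebra. To see this, describe $R_g$ as a space of $\theta$-submanifolds of $[0,1]^{2n}\times\bR^\infty$ that are standard near the boundary, and let little cubes act by insertion (compare \cite[Section 3]{Si}).

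We use the same letter for a graded monoid or module and for its singular chains. The genus grading is called \emph{weight}, and $H_{g,d}$ is homology in weight $g$ and degree $d$, integral unless stated otherwise. Choose a point $\sigma\in R_1$, and let $R/\sigma$ be the cone of right multiplication by $\sigma$. This is a left $R$-module, and $H_{g,d}(R/\sigma)=H_d(R_g,R_{g-1})$. Set
\[
c=0\ \text{ if } n=3,7,\qquad c=2\ \text{ otherwise}.
\]
Call an abelian group \emph{small} if it is annihilated by a power of $2$. Theorems \ref{main}, \ref{sharp} and \ref{top} follow from the cases $\theta=\nu$ and $\theta=\mathrm{id}$ of the next statement.

\begin{thm}\label{general}
The group $H_{g,d}(R/\sigma)$ is
\begin{enumerate}
\item[(a)] small if $d<g$;
\item[(b)] zero if $3d<2g-c$;
\item[(c)] nonzero for the pairs $(g,d)$ in Theorem \ref{sharp}.
\end{enumerate}
\end{thm}

Let $\beta\in H_1(R_2)$ be the class of the loop that exchanges two copies of $\sigma$. It comes from the space of unordered pairs of little $2n$-cubes, so $2\beta=0$. We will use the following standard consequence.

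\begin{lem}\label{left}
Left multiplication by $2\sigma$ is zero on $H_{*,*}(R/\sigma)$.
\end{lem}
\begin{proof}
Let $y$ be a chain with $\partial y=y'\sigma$, and let $h$ be the braiding homotopy between left and right multiplication by $\sigma$. Modulo $R\sigma$, the chain $\sigma y$ is homologous to $\pm h(y'\sigma)$. Moving $\sigma$ past $y'\sigma$ is homotopic to moving it past $y'$ and then past $\sigma$. The first move takes place in $R\sigma$, and the second traces out $y'\beta$. So $\sigma[y]=\pm[y']\beta$.
\end{proof}

\section{Complexes of isotropic vectors}\label{complexes}

A \emph{lattice} is a finitely generated free abelian group with a $(-1)^n$-symmetric form $\lambda$ and a quadratic refinement $q$. For even $n$ this means $q(v)=\lambda(v,v)/2\in\bZ$. For odd $n\neq3,7$ the refinement takes values in $\bZ/2$, and for $n=3,7$ it takes values in the zero group. The group $H_n(W_g)$ is the sum $H^g$ of $g$ hyperbolic planes. Every class $v$ is represented by an embedded sphere, whose normal bundle is trivial exactly when $q(v)=0$ \cite{Wa1}.

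A lattice $M$ is \emph{split of genus $g$} if $M\cong H^g\oplus K$, where $K$ is the radical and $q|_K=0$. Let $I(M)$ be the simplicial complex of finite sets $\tau\subset M$ that map bijectively to a basis of a summand of $M/K$, and on whose span $\lambda$ and $q$ vanish. Every simplex $\tau$ is half of a hyperbolic basis of a copy of $H^{|\tau|}$ in $M$. The orthogonal complement of any $H^k\subset M$ is split, by the classification of unimodular lattices through the signature and the Arf invariant. Hence $\tau^\perp$ is split of genus $g-|\tau|$ with radical $K\oplus\langle\tau\rangle$, and the link of $\tau$ is $I(\tau^\perp)$.

\subsection{Two lemmas on simplicial complexes}
A complex of dimension $m$ is \emph{$m$-spherical} if its reduced homology vanishes below degree $m$. The empty complex is $(-1)$-spherical. A complex is \emph{Cohen--Macaulay} (CM) of dimension $m$ if it is $m$-spherical and the link of each simplex $\tau$ is $(m-|\tau|)$-spherical. We write $*$ for the join of reduced chains.

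Following \cite{HW}, a map $\pi:X\to Y$ is a \emph{complete join} if it is onto on vertices, and the simplices of $X$ are the sets that $\pi$ maps bijectively onto simplices of $Y$. Both lemmas below are standard.

\begin{lem}\label{join}
Let $\pi:X\to Y$ be a complete join. If $Y$ is CM of dimension $m$, so is $X$. The kernel of $\pi_*$ on $\tilde H_m$ is then generated by the cycles $([x']-[x])*z$, where $\pi x=\pi x'$ and $z$ is a cycle in the link of $x$.
\end{lem}
\begin{proof}
Choose a section $s$ of $\pi$. Write a cycle as $[x]*z+z'$, with $z'$ not involving $x$. Subtracting $([x]-[s\pi x])*z$ replaces $x$ by $s\pi x$. Repeating this turns any cycle $w$ into $s\pi w$. Links in $X$ are complete joins over links in $Y$, so they are spherical by induction on $m$. Thus the subtracted cycles are boundaries in degrees below $m$.
\end{proof}

Let $X'$ be a full subcomplex of an $m$-dimensional complex $X$. Call a nonempty simplex $\tau$ \emph{bad} if it has no vertex in $X'$, and put $X'_\tau=X'\cap\mathrm{Link}(\tau)$.

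\begin{lem}\label{bad}
Suppose that $X'_\tau$ is $(m-|\tau|)$-spherical for every bad $\tau$. Then $H_i(X,X')=0$ for $i<m$.

Suppose also that, for each bad $\tau$ and each $z$ in a generating set of the top homology of $X'_\tau$, we are given a cycle of $X$ equal to $\pm\tau*z$ plus simplices with fewer bad vertices. Then $\tilde H_i(X')\cong \tilde H_i(X)$ for $i<m$, and these cycles together with $\tilde H_m(X')$ generate $\tilde H_m(X)$.
\end{lem}
\begin{proof}
Filter $C_*(X,X')$ by the number of bad vertices. The quotients are sums of the complexes $\tilde C_*(X'_\tau)$, shifted by $|\tau|$. This proves the first assertion. It also shows that the given cycles generate $H_m(X,X')$, and the second assertion follows from the exact sequence of the pair.
\end{proof}

\subsection{The linear complex}
In the symplectic case, part (a) below is due to van der Kallen and Looijenga \cite{KL}.

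\begin{prop}\label{linear}
Let $M$ be split of genus $g$ with radical $K$.
\begin{enumerate}
\item[(a)] $I(M)$ is CM of dimension $g-1$.
\item[(b)] $\tilde H_{g-1}(I(M))$ is generated by cycles that each lie in some complement of $K$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{join} and the description of links, (a) reduces to showing that all the $I(H^g)$ are spherical.

\textbf{Step 1:} We prove (a) for even $n$ and for $n=3,7$. Taking spans maps the simplices of $I(H^g)$ to the poset of nonzero isotropic subspaces of $\bQ^{2g}$. This poset is CM of dimension $g-1$ by the Solomon--Tits theorem. The simplices inside a summand of rank $r$ form the complex of partial bases of $\bZ^r$, which is $(r-1)$-spherical \cite{Ma}. So $I(H^g)$ is spherical by \cite[Theorem 9.1]{Qu}. The same proof works for alternating forms over $\bF_2$.

\textbf{Step 2:} We deduce (b) from (a) by induction on $g$. Any complement of $K$ gives a section of $I(M)\to I(M/K)$. So by Lemma \ref{join} it suffices to treat $([x']-[x])*z$, where $x'-x\in K$ and $z$ is a top cycle of $I(x^\perp)$. By induction we may assume that $z$ lies in a complement $L$ of $K\oplus\langle x\rangle$ in $x^\perp$. Choose $y\in L^\perp$ with $\lambda(x,y)=1$ and $q(y)=0$. Our cycle is the difference of $([x']-[y])*z$ and $([x]-[y])*z$. These lie in the complements $L\oplus\langle x',y\rangle$ and $L\oplus\langle x,y\rangle$.

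\textbf{Step 3:} We prove (a) for odd $n\neq3,7$. Let $J(M)$ be the complex defined without reference to $q$, which is CM by Step 1. Call $M$ \emph{defective} if its skew form is split but $q|_K\neq0$. In that case the full subcomplex $I(M)\subset J(M)$ on the vertices with $q=0$ is a complete join over $J(M/K)$, so it is CM. We prove the following by induction on $g$, the case $g=0$ being trivial.
\begin{enumerate}
\item[(1)] $I(H^g)$ is spherical, and $\tilde H_{g-1}(J(H^g))$ is generated by cycles on whose vertices some refinement of $\lambda$ vanishes.
\item[(2)] Assertion (b) holds for defective $M$ of genus $g$.
\end{enumerate}

For (1) apply Lemma \ref{bad} to $I(H^g)\subset J(H^g)$. If $\tau=\{x_1,\dots,x_k\}$ is bad, then $\tau^\perp$ is defective of genus $g-k$ and $X'_\tau=I(\tau^\perp)$. By (2) it suffices to consider a nonzero top cycle $z$ lying in a complement $L$ of $\langle\tau\rangle$ in $\tau^\perp$. A simplex of $z$ spans a Lagrangian of $L$ on which $q$ vanishes. So $L$, and hence $L^\perp$, has Arf invariant zero.

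If $k=1$, choose $y\in L^\perp$ with $\lambda(x_1,y)=1$. Since $q(x_1)=1$ we have $q(y)=0$, and we use the cycle $([x_1]-[y])*z$. If $k\geq2$ we use
\[
\partial[x_1,x_2,x_1+x_2]*([x_3]-[x_1+x_3])*\dots*([x_k]-[x_1+x_k])*z .
\]
In both cases, changing $q$ on $L^\perp$ gives a refinement that vanishes on all vertices of the cycle. This proves (1).

For (2), note that $q|_K$ is linear and nonzero. So every refinement on $M/K$ is the restriction of $q$ to a suitable complement of $K$. By (1), the cycles of $I(M)$ lying in complements therefore generate $\tilde H_{g-1}(J(M/K))$. The kernel of the projection is handled as in Step 2, where we arrange $q(y)=0$ by adding an element of $K$ to $y$.
\end{proof}

\subsection{The affine complex}
For a vertex $e$ of $I(M)$, let $\Af(M,e)\subset I(M)$ be the full subcomplex on the vertices $v$ with $\lambda(e,v)=1$.

\begin{prop}\label{affine}
If $M$ is split of genus $g\geq1$, then $\Af(M,e)$ is CM of dimension $g-1$.
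\end{prop}
\begin{proof}
The map $w\mapsto w-v$ identifies the link of a vertex $v$ with $I(\langle e,v\rangle^\perp)$, which is CM of dimension $g-2$. It remains to prove sphericity. We use induction on $g$, and by Lemma \ref{join} we may assume $K=0$.

Let $X\subset I(M)$ be the union of $I(e^\perp)$ and of the simplices on which $\lambda(e,-)$ takes values in $\{0,1\}$ and is not identically zero. In a simplex of the second kind, the vertices of value $0$ form a simplex of $I(e^\perp)$. So $X$ is a complex, and $I(e^\perp)$ and $\Af(M,e)$ are full subcomplexes of it.

\textbf{Step 1:} We show that $X$ is spherical. Apply Lemma \ref{bad} with $X'=I(e^\perp)$. For a bad simplex $\tau=\{v_0,\dots,v_p\}$, the complex $X'_\tau$ is the link of $\{v_1-v_0,\dots,v_p-v_0\}$ in $I(\langle e,v_0\rangle^\perp)$. It is $(g-1-|\tau|)$-spherical. So $\tilde H_i(I(e^\perp))\to\tilde H_i(X)$ is onto for $i\leq g-2$. The source vanishes unless $i=g-2$. In that degree it is generated by cycles in complements $L$ of $\langle e\rangle$ in $e^\perp$, by Proposition \ref{linear}. The hyperbolic plane $L^\perp$ contains a vertex $v$ with $\lambda(e,v)=1$, and $v$ cones off such a cycle.

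\textbf{Step 2:} Now apply Lemma \ref{bad} with $X'=\Af(M,e)$. For a bad simplex $\tau=\{x_1,\dots,x_k\}$ we have $X'_\tau=\Af(\tau^\perp,e)$, which is $(g-1-k)$-spherical by induction. Put $e'=e-\sum x_i$. Extend $x_1,\dots,x_k,e'$ to a hyperbolic basis of $M$, and let $y_i$ be the partner of $x_i$. Then $\lambda(e,y_i)=1$, and $L=\langle x_1,y_1,\dots,x_k,y_k\rangle^\perp$ contains $e'$.

The complex $\Af(\tau^\perp,e)$ is a complete join over its subcomplex $\Af(L,e')$. By Lemma \ref{join} its top homology has generators of two kinds. The first kind are cycles $z$ of $\Af(L,e')$, for which we use
\[
([x_1]-[y_1])*\dots*([x_k]-[y_k])*z .
\]
The second kind are cycles $([v']-[v])*z$ with $v'-v\in\langle\tau\rangle$. By telescoping and renumbering we may assume $v'=v+x_1$, and we use
\[
\partial[x_1,v,v+x_1]*([x_2]-[v+x_2])*\dots*([x_k]-[v+x_k])*z .
\]
Both are cycles of $X$ of the required form. Hence $\tilde H_i(\Af(M,e))\cong\tilde H_i(X)=0$ for $i<g-1$.
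\end{proof}

\section{Two simplicial resolutions}\label{resolution}

Bounding a bar construction by cutting along arcs is the method of \cite{GKRW2} and \cite{Si}. We use different arc complexes, and we keep track of the permutations of the arcs. These permutations are the reason that only $2$-torsion survives below slope $1$.

Let $V_j=\natural_j\,S^n\times D^n$, with $V_0=D^{2n}$. Let $V$ be a copy of $V_j$ with a marked face $[0,1]^{2n-1}\subset\partial V$, and with any $\theta$-structure near $\partial V$ that is standard on that face. Gluing along the face gives a left $R$-module
\[
N(V)=\coprod_{g\geq0}\cM(W_g\natural V).
\]
Put $W=W_g\natural V$, so that $H_n(W)$ is split of genus $g$.

In the \emph{linear case} write $V=V_j\natural(\Sigma\times D^n)$ with $\Sigma=D^n$. In the \emph{affine case}, which requires $j\geq1$, write $V=V_{j-1}\natural(\Sigma\times D^n)$ with $\Sigma=S^n$. Fix an $n$-disc $U\subset\mathrm{int}(\Sigma)$ such that $U\times\partial D^n$ lies in $\partial V$, away from the marked face.

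\begin{defn}
An \emph{arc} is an embedding $\varphi:D^n\times D^n\to W$ with $\varphi^{-1}(\partial W)=D^n\times\partial D^n$ which, near this subset, equals $\iota\times\mathrm{id}$ for a little disc $\iota:D^n\to \mathrm{int}(U)$. Its \emph{core} is $\varphi(0\times D^n)$.

In the linear case, the \emph{class} of $\varphi$ is the difference in $H_n(W)$ between its core and $\iota(0)\times D^n$. We put $Y=I(H_n(W))$ and $m=g-1$.

In the affine case, attach a handle along $U\times\partial D^n$ to get $W^+\cong W_{g+1}\natural V_{j-1}$. The core closes up to a sphere in $W^+$, which defines the \emph{class} of $\varphi$. We put $Y=\Af(H_n(W^+),e)$ and $m=g$, where $e$ is the suitably oriented class of $\Sigma\times0$.
\end{defn}

In both cases $Y$ is CM of dimension $m$. Let $X_p$ be the space of ordered $(p+1)$-tuples of disjoint arcs whose classes form a $p$-simplex of $Y$. The symmetric group $\fS_{p+1}$ acts freely on it. We glue the spaces $X_p\times_{\fS_{p+1}}\Delta^p$ along faces to get a space $|X|$ with a map to $Y$.

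\begin{prop}\label{connectivity}
$\tilde H_i(|X|)=0$ for $i<m$.
\end{prop}

We use two results on cubes of spaces. The first is due to Goodwillie and Klein \cite[Theorem B]{GK}. Consider $r\geq2$ handles of indices $q_i\leq d-3$, to be embedded disjointly in a $d$-manifold with fixed disjoint boundary values. Then the cube of embedding spaces of subsets of the handles is $(3-d+\sum(d-q_i-2))$-cartesian. The second is a case of the dual Blakers--Massey theorem \cite[Theorem 2.6]{Go}. If all positive dimensional faces of an $r$-cube that contain its terminal vertex are $0$-cartesian, then the cube is $(r-1)$-cocartesian.

\begin{proof}
For a simplex $\tau$ of $Y$, let $E_\tau$ be the space of disjoint arcs $(\varphi_v)_{v\in\tau}$ with $\varphi_v$ of class $v$. Put $E_\emptyset=*$. We claim that the cube $(E_{\tau'})_{\tau'\subset\tau}$ is $0$-cartesian. Let $r=|\tau|$.

For $r=1$ we must realize a vertex $v$ by an arc. By the Hurewicz theorem and the Whitney trick, there is an embedded core of class $v$. Since $q(v)=0$, the framing near its boundary extends over it.

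For $r\geq2$, recording the little discs fibers our cube over a cube of configuration spaces of $U$. The latter is $(3-n+r(n-2))$-cartesian, hence $0$-cartesian. So it suffices to prove the claim with the little discs fixed. For $r=2$ it says that two arcs of intersection number zero can be made disjoint by isotopies, which is the Whitney trick. For $r\geq3$ the cube is $(3-2n+r(n-2))$-cartesian, and this number is at least $n-3\geq 0$. Prescribing the classes does not affect this, since it only selects path components of the spaces of single arcs.

If $\tau$ is a $p$-simplex, its cube is therefore $p$-cocartesian. This means that the preimage $|X|_\tau$ of the closed simplex $\tau$ is $(p-1)$-connected. Now $|X|$ is the homotopy colimit of the $|X|_\tau$. Filtering this diagram by $\dim\tau$, as in \cite[Section 9]{Qu}, shows that $H_d(Y,|X|)$ is built from subquotients of sums of the groups
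\[
\tilde H_{i-1}\bigl(\mathrm{Link}(\tau);\tilde H_{t-1}(|X|_\tau)\bigr),\qquad i+t=d .
\]
These vanish unless $i\geq m-p$ and $t\geq p+1$. So $H_d(Y,|X|)=0$ for $d\leq m$, and the result follows.
\end{proof}

\subsection{Orbits and stabilizers}
Put $(h,j')=(p+1,j+p+1)$ in the linear case and $(h,j')=(p,j+p-1)$ in the affine case. The space $X_p$ is empty for $g<h$.

\begin{lem}\label{orbit}
Let $g\geq h$, and fix $p+1$ disjoint little discs. Then $\Diff(W,\partial)$ acts transitively on the elements of $X_p$ with these little discs. Cutting $W$ along such an element gives $W_{g-h}\natural V_{j'}$.
\end{lem}
\begin{proof}
Consider first the linear case with $j=0$. Extend the classes of the arcs $\varphi_i$ to a hyperbolic basis of a copy of $H^h$. By the Whitney trick, the new basis vectors are represented by disjoint framed spheres $\psi_i$, where $\psi_i$ is plumbed once with $\varphi_i$ and misses the other arcs. If one such $\psi_i$ is given in advance, we can keep it.

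A neighborhood of the arcs, the spheres and a boundary ball containing $U\times\partial D^n$ is a copy of $W_h$, in which the $\varphi_i$ and $\psi_i$ are standard. Its complement is parallelizable and $(n-1)$-connected, with boundary a sphere and lattice $H^{g-h}$. By Wall's classification \cite{Wa1} the complement is diffeomorphic, relative to the boundary, to the connected sum of $W_{g-h,1}$ and a homotopy sphere. That sphere lies in the inertia group of $\#_gS^n\times S^n$, which is trivial \cite{Wa2,Ko}. So a diffeomorphism of $W$ takes the $\varphi_i$ and $\psi_i$ to the standard ones.

For general $j$, regard $W$ as $W_{g+j}$ cut along $j$ standard arcs. The linear case follows by applying the above to all $j+p+1$ arcs.

In the affine case, $\varphi_0$ closes up in $W_{g+j}$ to a framed sphere that is plumbed once with the last standard arc and misses the others. We take it as the sphere given in advance, and so make $\varphi_0$ standard. Cutting along $\varphi_0$ turns $S^n\times D^n$ into $D^n\times D^n$. The other $p$ arcs then form a simplex of the linear complex of $W_g\natural V_{j-1}$, and the linear case applies.
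\end{proof}

\begin{con}\label{cone}
Let $\cC$ be the cone, on chains, of the map of left $R$-modules
\[
\coprod_g\,(|X|\times\Bun(W))\hq\Diff(W,\partial)\longrightarrow N(V).
\]
By Proposition \ref{connectivity},
\begin{equation}\label{Cvanish}
H_{g,d}(\cC)=0\quad\text{for $d<g$ (linear case)},\qquad\text{for $d\leq g$ (affine case)}.
\end{equation}
Let $N_p=\coprod_g(X_p\times\Bun(W))\hq\Diff(W,\partial)$, and let $\bar N_p$ be the chains of $N_p/\fS_{p+1}$ with coefficients twisted by the sign character. The skeleta of $|X|$ filter $\cC$ by submodules. The quotients are $N(V)$ and the shifts $\bar N_p[p+1]$ for $p\geq0$.

The linear construction also applies to the module $R$ itself, with $U\times\partial D^n$ in the right face of $W_g$. In that case $\cC$ is $\bZ$ in weight $0$.
\end{con}

For a left $R$-module $M$, let $\Q M=\bZ\otimes^{\mathbb L}_RM$ be the bar construction. Let $B_p$ be the space of $p+1$ ordered disjoint little discs in $U$, each with a $\theta$-structure on $D^n\times D^n$ extending the one induced near $D^n\times\partial D^n$. It is connected, and $\fS_{p+1}$ acts freely on it. Restriction to the arcs is an equivariant fibration $N_p\to B_p$ that is unchanged by the action of $R$.

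Cut $W_h\natural V$ along one simplex to get a copy $V'$ of $V_{j'}$. By Lemma \ref{orbit} and isotopy extension, gluing the arcs back in gives an equivalence of $R$-modules from $N(V')$ to the fiber, raising weight by $h$. Forming the bar construction fiberwise, we get a Serre spectral sequence
\begin{equation}\label{serre}
H_i\bigl(B_p/\fS_{p+1};H_{g-h,t}(\Q N(V'))\otimes\mathrm{sgn}\bigr)\Longrightarrow H_{g,i+t}(\Q\bar N_p).
\end{equation}
The coefficient system $H_{0,0}(\Q N(V'))=\bZ$ is constant and $B_p$ is connected. Therefore
\begin{equation}\label{sign}
H_{h,0}(\Q\bar N_p)=\bZ/2\qquad\text{for }p\geq1 .
\end{equation}

\section{Proof of Theorem \ref{general}}\label{proof}

\subsection{The bar construction}
\begin{thm}\label{bar}
The group $H_{g,d}(\Q\bZ)$ vanishes for $d<g$, and is a finite $2$-group for $d=g\geq2$. For every $V$, the group $H_{g,d}(\Q N(V))$ vanishes for $d<g$, and is a finite $2$-group for $d=g\geq1$.
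\end{thm}
\begin{proof}
Let $g\geq1$, and assume both statements in smaller weights.

\textbf{Step 1:} Let $\cC$ come from the linear resolution of $R$, and let $\cC_{>0}$ be the kernel of $\cC\to\bZ$. Filter $\cC_{>0}$ by weight. Then $(\Q\cC_{>0})_g$ is built from the complexes $(\Q\bZ)_{g-a}\otimes\cC_a$ with $a\geq1$. By induction and \eqref{Cvanish}, these have no homology below degree $g$. So $H_{g,d}(\Q\cC)\to H_{g,d}(\Q\bZ)$ is onto for $d\leq g$.

Since $\Q R\simeq\bZ$, the complex $(\Q\cC)_g$ is built from the $(\Q\bar N_p)_g[p+1]$ with $p<g$. Here $h=p+1$. By \eqref{serre} and induction, these complexes have no homology below degree $g$, and their homology in degree $g$ is a finite $2$-group if $p+1<g$. By \eqref{sign} the same is true if $p+1=g\geq2$. This proves the first statement.

\textbf{Step 2:} We prove the second statement by induction on $j$. For $j=0$, the cone of $R\to N(V)$ has homology only in weight $0$ and in positive degrees. By Step 1, $H_{g,d}(\Q N(V))=0$ for $d\leq g$.

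For $j\geq1$, let $\cC$ come from the affine resolution. Filtering by weight and using Step 1 and \eqref{Cvanish}, we find $H_{g,d}(\Q\cC)=0$ for $d\leq g$. In these degrees $H_{g,d}(\Q N(V))$ is therefore built from subquotients of the groups $H_{g,d-p}(\Q\bar N_p)$ with $0\leq p\leq g$. Now $h=p$. The coefficients in \eqref{serre} are covered by the induction on $j$ if $p=0$, and by the induction on $g$ if $p>0$. So these groups vanish for $d<g$. For $d=g$ they are finite $2$-groups, by \eqref{serre} if $p<g$ and by \eqref{sign} if $p=g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(a)]
Let $J\subset R/\sigma$ be the part of positive weight. The homology of $\Q(R/\sigma)$ is $\bZ$ in bidegrees $(0,0)$ and $(1,1)$, and it maps isomorphically onto that of $\Q\bZ$ in these bidegrees. By Theorem \ref{bar}, $H_{g,d}(\Q J)$ is small for $d<g$. It vanishes for $g=0$.

We use induction on $g$, the case $g=1$ being clear. Let $\sigma\backslash R$ be the cone of left multiplication by $\sigma$. It is a right $R$-module with the same homology as $R/\sigma$. The cone of left multiplication by $\sigma$ on $J$ is $(\sigma\backslash R)\otimes_R^{\mathbb L}J$. In weight $g$ it is built from the complexes $(\sigma\backslash R)_a\otimes(\Q J)_{g-a}$ with $a<g$. By induction and the K\"unneth theorem, its homology is small in degrees $d<g$.

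So for $d<g$ the map $\sigma:H_{g-1,d}(J)\to H_{g,d}(J)$ has small cokernel. Its image is small by Lemma \ref{left}. Hence $H_{g,d}(J)$ is small.
\end{proof}

\subsection{Homology in degree one}
Let $G_g$ be the isometry group of $H^g$, with hyperbolic basis $e_i,f_i$. It contains $\mathrm{GL}_g(\bZ)$, acting on the $e_i$ and dually on the $f_i$. By Kreck's theorem \cite{Kr} (see also \cite[Section 2]{GRW2}), the map $\pi_1R_g\to G_g$ is onto. Its kernel is naturally an extension of $\mathrm{Hom}(H^g,S\pi_n\mathrm{SO}(n))$ by $\Theta_{2n+1}$. In particular, the kernel is generated by $g$ copies of the kernel in genus one, and these are conjugate under permutations of the summands.

Let $R^q_g\to R_g$ be the covering given by the stabilizer of the quadratic form $\sum x_iy_i$ on $H^g/2$. These coverings form a graded monoid $R^q$, which equals $R$ unless $n=3,7$. The loop $\beta$ swaps the two summands of $H^2$, so it lifts to $R_2^q$.

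\begin{lem}\label{low}
The cokernel of $H_1(R_1\times R_1)\to H_1(R_2)$ is generated by $\beta$, and it is zero if $n=3,7$. There is $t\in H_1(R_1^q)$ with $\sigma\beta=\sigma^2t$ in $H_1(R_3^q)$.
\end{lem}
\begin{proof}
By the description of the kernel, it suffices to prove the same statements for the isometry groups. The group $G_2$ acts transitively on the oriented edges of the connected graph $I(H^2)$. So it is generated by the swap and the stabilizer of $e_1$. That stabilizer is generated by elements of $G_1\times G_1$ and conjugates of an elementary matrix in $\mathrm{GL}_2(\bZ)$. An elementary matrix is the product of $\mathrm{diag}(1,-1)$ and a conjugate of the swap. Thus $\beta$ generates the cokernel. For $n=3,7$, the group $G_2=\mathrm{Sp}_4(\bZ)$ is generated by transvections, each conjugate into $G_1$.

Finally, a transposition and $\mathrm{diag}(1,1,-1)$ agree in $H_1(\mathrm{GL}_3(\bZ))=\bZ/2$. This gives $t$.
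\end{proof}

\subsection{The prime $2$}
From now on chains have coefficients in $\bF_2$. Let $\cH=\mathrm{Tor}^R(\bF_2,\bF_2)$. Since $R$ is an $E_2$-algebra, $\cH$ is a connected bigraded Hopf algebra, with coproduct given by deconcatenation. By Theorem \ref{bar}, $\cH_{g,d}=0$ for $d<g$, and $\Delta=\bigoplus\cH_{g,g}$ is a quotient Hopf algebra of finite type. This is the stability Hopf algebra of Randal-Williams \cite{RW}.

Let $A(1)$ be the sub-Hopf algebra of the Steenrod algebra generated by $\mathrm{Sq}^1$ and $\mathrm{Sq}^2$. Its defining relations are $(\mathrm{Sq}^1)^2=0$ and $(\mathrm{Sq}^2)^2=\mathrm{Sq}^1\mathrm{Sq}^2\mathrm{Sq}^1$. Its primitives are spanned by $\mathrm{Sq}^1$ and $[\mathrm{Sq}^1,\mathrm{Sq}^2]$, which generate an exterior algebra $E(1)$. Let $\cA$ be the dual of $E(1)$ if $n=3,7$, and the dual of $A(1)$ otherwise. We place its part of degree $g$ in bidegree $(g,g)$.

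\begin{prop}\label{quotient}
There is a surjection of Hopf algebras $\Delta\to\cA$ which is bijective in weights at most $2$.
\end{prop}

We first show how this finishes the proof. Detecting unstable classes by such a quotient is the idea of \cite{Wang}, and the induction below is Adams' approximation argument \cite{Ad}.

\begin{proof}[Proof of Theorem \ref{general}(b) and (c)]
The $\cH$-comodule $M=\mathrm{Tor}^R(\bF_2,R/\sigma)$ is $\cH_{0,0}\oplus\cH_{1,1}$. A module is recovered from its bar construction by the cobar construction. Filtering by word length gives a spectral sequence
\[
E_2^{s,g,\varepsilon}=\Cotor^s_{\cH}(\bF_2,M)_{g,g+\varepsilon}\Longrightarrow H_{g,d}(R/\sigma;\bF_2),\qquad d=g+\varepsilon-s .
\]
The filtration is finite in each weight. We have $\varepsilon\geq0$, and $d_r$ raises $s$ by $r$ and $\varepsilon$ by $r-1$. Give bidegree $(g,g+\varepsilon)$ the total degree $T=g+3\varepsilon$. Then $T-3s=3d-2g$, and each differential lowers this number by $3$.

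The groups $\Cotor_{\cA}(\bF_2,M)$ lie in $\varepsilon=0$, and they are classical. They are the Adams $E_2$-terms of $ku/2$ and $ko/2$, and can be read off from \cite[Section 3.1]{Ra}. They are nonzero exactly for $(g,d)=(0,0)$ and for the pairs in Theorem \ref{sharp}. All of these satisfy $-c\leq T-3s\leq0$.

Let $\cK=\cH\,\square_{\cA}\,\bF_2$ and $\bar\cK=\cK/\bF_2$. By the Milnor--Moore theorem \cite{MM}, $\cH\cong\cK\otimes\cA$ as $\cA$-comodules. Classes of $\cH$ with $\varepsilon>0$ have $T\geq4$. So by Proposition \ref{quotient}, $\bar\cK$ lies in $T\geq3$. Change of rings gives an exact sequence, in which we omit the first variable $\bF_2$:
\[
\Cotor^{s-1}_{\cH}(\bar\cK\otimes M)\to\Cotor^s_{\cH}(M)\to\Cotor^s_{\cA}(M)\to\Cotor^s_{\cH}(\bar\cK\otimes M).
\]
Filtering $\bar\cK$ by weight, we build $\bar\cK\otimes M$ from copies of $M$ with $T$ raised by at least $3$. Induction on $s$ now shows that $\Cotor^s_{\cH}(M)$ vanishes for $T-3s<-c$. Hence $H_{g,d}(R/\sigma;\bF_2)=0$ for $3d<2g-c$. In this range the integral group is thus $2$-divisible. It is also small by (a), so it is zero. This proves (b).

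The last term of the exact sequence vanishes for $T-3s<3-c$, and in particular for $T-3s\leq0$. So every class of $\Cotor_{\cA}(M)$ lifts to $E_2$. A lift is not a boundary, because it has $\varepsilon=0$. It supports no differential, because the target has $T-3s\leq-3$. So $H_{g,d}(R/\sigma;\bF_2)\neq0$ for the listed pairs. For these pairs $H_{g,d-1}(R/\sigma;\bZ)=0$ by (b), and (c) follows from the universal coefficient theorem.
\end{proof}

To prove Proposition \ref{quotient} we reduce modulo $2$. Let $S$ be the nerve of the groupoid of nondegenerate quadratic forms on the spaces $\bF_2^{2g}$. It is a graded monoid under orthogonal sum. Let $S'$ be the corresponding monoid of symplectic forms. The action on homology gives compatible maps $R^q\to S$ and $R\to S'$.

Let $\cB$ be the graded algebra dual to the coalgebra $\bigoplus_g\mathrm{Tor}^S_{g,g}(\bF_2,\bF_2)$, and define $\cB'$ from $S'$ in the same way. Let $a_0,a_1\in\cB_1$ be dual to the planes of Arf invariant $0$ and $1$, and put $a=a_0+a_1$. The next section proves the following.

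\begin{prop}\label{identities}
The Tor groups of $S$ and $S'$ vanish for $d<g$. The map $\cB'\to\cB$ is injective, its image contains $a$, and $a^2=0$. There is $b\in\cB_2$ with $\langle b,[\beta]\rangle=1$ such that
\begin{enumerate}
\item[(1)] $b^2=a_0ba_0+a_1ba_1$;
\item[(2)] $x=ab+ba$ lies in $\cB'$, and $x^2=0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{quotient}]
By Lemma \ref{low} there is a $1$-cycle $\eta$ of $R_2^q$ in the class $\beta+\sigma t$, and a chain $w$ with $\partial w=\sigma\eta$. Then $\zeta=[\sigma|\eta]+[w]$ is a cycle of bidegree $(3,3)$ in the bar complex of $R^q$. Its reduced coproduct is $[\sigma]\otimes[\eta]$, and $[\eta]$ is homologous to $[\beta]$. So $\langle ab,\zeta\rangle=1$ and $\langle ba,\zeta\rangle=0$. Hence $x$ pulls back to a nonzero element of the dual Hopf algebra $\Delta^\vee$.

We have $\Delta_1=\bF_2$, and $\Delta_2$ is the cokernel in Lemma \ref{low} reduced modulo $2$. If $n=3,7$ then $\Delta_2=0$, so $a$ and $x$ are primitive in $\Delta^\vee$. They square to zero, and they commute because $[a,x]=[a^2,b]=0$. This gives a map of Hopf algebras $E(1)\to\Delta^\vee$.

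If $n\neq3,7$, the map $\cB\to\Delta^\vee$ kills $a_1$. So $b^2=aba=ax$ in $\Delta^\vee$, and $b$ spans $\Delta_2^\vee$. If $b$ were primitive, then $x$ and $b^2$ would be too, whereas $ax$ would have reduced coproduct $a\otimes x+x\otimes a\neq0$. So the reduced coproduct of $b$ is $a\otimes a$. This gives a map of Hopf algebras $A(1)\to\Delta^\vee$.

In both cases the map is injective on primitives, hence injective. Its dual is the required surjection.
\end{proof}

\section{Relations for quadratic spaces over $\bF_2$}\label{relations}

In this section we prove Proposition \ref{identities}. All vector spaces are over $\bF_2$ and carry an alternating form $\lambda$. The genus is half the rank of $\lambda$. A \emph{plane} is a nondegenerate subspace of genus one. A nondegenerate quadratic space is \emph{even} or \emph{odd} according to its Arf invariant, and a \emph{root} is a vector with $q=1$.

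\subsection{Cycles of splittings}
Let $F(M)$ be the complex spanned by the chains $0=u_0<\dots<u_s$ of nondegenerate subspaces of $M$. The differential is the sum of the omissions of $u_1,\dots,u_s$. For nondegenerate $L$ of genus $g$, let $C(L)$ be the quotient of $F(L)$ by the chains with $u_s\neq L$. Put $\St(L)=H_g(C(L))$.

Let $e$ be a nonzero vector in a plane $P$. If $u\subset e^\perp$ is nondegenerate, so is $u+P$. We write $\times$ for the shuffle product of chains formed with such sums. The first assertion of the next lemma is due to van der Kallen and Looijenga \cite{KL}. We adapt their argument to obtain generators.

\begin{lem}\label{generators}
The homology of $C(L)$ is concentrated in degree $g$. For $g\geq1$, the space $\St(L)$ is spanned by the cycles $z\times(0<P)$. Here $0\neq e\in P$ and $z\in\St(L')$, where $L'$ is any complement of $\langle e\rangle$ in $e^\perp$.
\end{lem}
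\begin{proof}
Let $D(M)$ be spanned by the pairs $(u_0<\dots<u_s;\tau)$, where $\tau\subset u_s^\perp$ is a possibly empty simplex of $I(M)$. Such a pair has degree $s+|\tau|$. The differential is that of $F(M)$ plus the omissions of vertices of $\tau$.

Filtering by $|\tau|$ gives the quotients $F(\tau^\perp)[|\tau|]$. For a given $\tau$, choose mutually orthogonal planes $P_e\ni e$ for $e\in\tau$. For $\tau'\subset\tau$, let $\kappa_{\tau'}$ be the sum, over all orderings of $\tau'$, of the chain of partial sums of these planes. Then $\partial\kappa_{\tau'}=\sum_{e\in\tau'}\kappa_{\tau'\setminus e}$. So every cycle $\omega$ of $F(\tau^\perp)$ is the leading term of the cycle
\[
\sum_{\tau'\subset\tau}(\omega\times\kappa_{\tau'};\tau\setminus\tau').
\]
Hence these cycles span $H_*(D(M))$, and $H_*(D(M))\cong\bigoplus_\tau H_{*-|\tau|}(F(\tau^\perp))$.

Filtering instead by $u=u_s$ gives the quotients $C(u)\otimes\tilde C_*(I(u^\perp))[1]$, and $I(u^\perp)$ is spherical. Assume the first assertion in genus less than $g$. Then for $M$ of genus $h<g$, the homology of $D(M)$, and so that of $F(M)$, lies in degree $h$. Since $F(L)$ is acyclic for $g\geq 1$, the homology of $D(L)$ lies in degree $g$. By the second filtration, so does the homology of the kernel of $D(L)\to C(L)$. This proves the first assertion, and shows that $H_g(D(L))\to\St(L)$ is onto.

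Thus $\St(L)$ is spanned by the cycles $\omega\times\kappa_\tau=(\omega\times\kappa_{\tau\setminus e})\times(0<P_e)$ with $e\in\tau$. Grouping the chains of $\omega\times\kappa_{\tau\setminus e}$ by their last term $L'$ writes it as a sum of elements of the spaces $\St(L')$.
\end{proof}

In weight $g$, the bar complex of $S$ computes the homotopy orbits of $\mathrm O(L,q)$ on $C(L)$, summed over the isometry classes $(L,q)$. The same holds for $S'$ with $\mathrm{Sp}(L)$. This gives the vanishing in Proposition \ref{identities}. It also shows that an element of $\cB_g$ assigns a functional on $\St(L)$ to each $(L,q)$, invariantly under isometries. The subalgebra $\cB'$ consists of the elements that do not depend on $q$.

Maximal chains in $L$ correspond to \emph{splittings} $(P_1,\dots,P_g)$ of $L$ into orthogonal planes. Call a function on splittings \emph{negligible} if it is a sum of functions that each depend on some adjacent pair $P_i,P_{i+1}$ only through $P_i\oplus P_{i+1}$. The dual of $\St(L)$ is the space of functions modulo negligible ones. The product of $\cB$ is
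\[
(ff')(P_1,\dots,P_{g+h})=f(P_1,\dots,P_g)\,f'(P_{g+1},\dots,P_{g+h}),
\]
for any choice of representatives on the subspaces. Constants are negligible in genus two. Therefore $a_0^2=a_1^2$ and $a_0a_1=a_1a_0$, and so $a^2=0$. The element $a$ is the constant function $1$, which lies in $\cB'$.

\subsection{The elements $b$ and $x$}
An even space $U$ of genus two has six roots. They are the nonzero vectors of two orthogonal odd planes $A^0$ and $A^1$. Two roots lie in different $A^i$ exactly when they are distinct and orthogonal. A plane $P\subset U$ has one or three roots, all in the same $A^i$, and we put $b(P,P^\perp)=i$. Relabelling the $A^i$ adds a constant. Setting $b=0$ on odd spaces, we therefore get an element $b\in\cB_2$. On even spaces
\begin{equation}\label{swap}
b(P,P')+b(P',P)=1 .
\end{equation}
The class $[\beta]$ corresponds to the cycle $(P,P')+(P',P)$, so $\langle b,[\beta]\rangle=1$.

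\begin{lem}\label{indep}
The element $x=ab+ba$ does not depend on $q$.
\end{lem}
\begin{proof}
We regard two-element sets as $\bZ/2$-torsors, and write $\otimes$ for their product. For a plane $P$, let $\Omega(P)$ be the set of its three even forms. For $U$ of genus two, let $\Omega(U)$ be the set of its six odd forms. In both cases let $o(-)$ be the set of orderings of $\Omega(-)$ up to even permutations. A splitting $(P,P')$ of $U$ identifies $\Omega(U)$ with $\Omega(P)\sqcup\Omega(P')$. Concatenation then gives an isomorphism $o(P)\otimes o(P')\cong o(U)$. After choosing base points in these torsors, the isomorphism becomes a number $w(P,P')\in\bF_2$, which does not involve $q$.

For a nondegenerate quadratic space $U$, let $d(U)$ be the set of the two families of maximal totally singular subspaces of $U\otimes\bF_4$. Direct sum gives associative isomorphisms $d(U)\otimes d(U')\cong d(U\oplus U')$. Transvections act nontrivially on both $o$ and $d$, and they generate the orthogonal group of a plane. So we may identify $d(P)$ with $o(P)$, naturally in the quadratic plane $P$. Choose base points in all $d(U)$, compatibly with this identification. The isomorphisms for $d$ become numbers $w'(U,U')$. By associativity, $w'(P_1,P_2)+w'(P_2,P_3)$ is negligible.

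Now $b'=w+w'$ describes a natural map from the splittings of $U$ to $o(U)\otimes d(U)$. So it defines an element $b'\in\cB_2$. The element $ab'+b'a$ is represented by $w(P_1,P_2)+w(P_2,P_3)$, and does not depend on $q$.

It remains to compare $b$ and $b'$. Transvections act trivially on $o(U)\otimes d(U)$, and for odd $U$ they generate $\mathrm O(U)=\fS_5$. For even $U$, the group $\mathrm O(U)=\fS_3\wr\fS_2$ is generated by the transvections and an involution exchanging $A^0$ and $A^1$. This involution acts on $\Omega(U)$ by three transpositions and fixes $d(U)$. So $b$ and $b'$ transform by the same character, and the function $b+b'$ is invariant. By Witt's theorem it depends only on the Arf invariants of the two planes. It is thus a sum of products $a_ia_j$, and these commute with $a$.
\end{proof}

\subsection{The relation in genus four}
Let $\rho(P)$ be the sum of the roots of a plane $P$. It is the unique root if $P$ is even, and it is zero if $P$ is odd.

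\begin{lem}\label{three}
Let $L$ be even of genus three, and let $\phi:L\to\bF_2$ be linear. Then the function
\[
\phi\bigl(b(P_2,P_3)\rho(P_1)+\rho(P_2)+b(P_1,P_2)\rho(P_3)\bigr)
\]
is negligible.
\end{lem}
\begin{proof}
Let $\hat L$ be the space of subsets of $\{1,\dots,8\}$ modulo complements. Identify $L$ with the subsets of even size, with $q(Z)=|Z|/2$, and extend $\phi$ to $\hat L$. The roots are the pairs. An odd plane consists of the even subsets of a triple. For an even plane $P$, the two odd planes in $P^\perp$ give disjoint triples $T^0(P)$ and $T^1(P)$, and $\rho(P)=T^0(P)+T^1(P)$ is the remaining pair. The other nonzero vectors of $P$ are obtained by adding a point of that pair to either triple.

Let $Z_1$ be the triple of $P_1$ if $P_1$ is odd. If $P_1$ is even, let $Z_1$ be the triple $T^i(P_1)$ that contains the roots of $P_3$. Define $Z_3$ in the same way, with $P_1$ and $P_3$ exchanged. By the definition of $b$, the vector $Z_1+b(P_2,P_3)\rho(P_1)$ depends only on $P_1$. Likewise $Z_3+b(P_1,P_2)\rho(P_3)$ depends only on $P_3$. So it suffices to show that $Z_1+Z_3=\rho(P_2)$.

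Either one plane is even, or all three are. If only $P_2$ is even, then $Z_1$ and $Z_3$ are its two triples. If only $P_1$ or only $P_3$ is even, then $Z_1=Z_3$ and $\rho(P_2)=0$.

If all are even, the $D_i=\rho(P_i)$ are disjoint pairs. Name the other two points $s,t$ so that the triples of $P_1$ are $D_2\cup\{s\}$ and $D_3\cup\{t\}$. If $D_2\cup\{s\}$ were also a triple of $P_3$, then $P_1$ and $P_3$ would contain sets meeting in three points, contradicting orthogonality. So the triples of $P_3$ are $D_2\cup\{t\}$ and $D_1\cup\{s\}$. Thus $Z_1+Z_3=D_1\cup D_3\cup\{s,t\}$, which is the complement of $D_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identities}(1)]
Both sides vanish on odd spaces. On an even space $L$ of genus four, their sum is the function
\[
f=b(P_1,P_2)\,b(P_3,P_4)+b(P_2,P_3).
\]
We show that $f$ vanishes on a generator $z\times(0<P)$ from Lemma \ref{generators}. Let $v\mapsto\bar v=v+\phi(v)e$ be the projection from $L'$ to $P^\perp$. It preserves $\lambda$. A splitting $(Q_1,Q_2,Q_3)$ of $L'$ contributes the four splittings
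\[
(Q_1,\dots,Q_k,P^k,\bar Q_{k+1},\dots,\bar Q_3),\qquad 0\leq k\leq3,
\]
where $P^k\ni e$ is the complement of the other three planes. Put
\begin{gather*}
U_k=Q_k\oplus P^k=P^{k-1}\oplus\bar Q_k,\qquad \delta_k=b(Q_k,P^k)+b(P^{k-1},\bar Q_k),\\
b_{ij}=b(Q_i,Q_j),\qquad \bar b_{ij}=b(\bar Q_i,\bar Q_j).
\end{gather*}
The sum of $f$ over the four splittings is
\[
f'=\delta_1\bar b_{23}+\bar b_{12}+\delta_2+b_{12}\delta_3+b_{23},
\]
and we must show that $f'(z)=0$. Note that $\delta_k=0$ if $U_k$ is odd.

Suppose that $q(e)=1$. The planes $P^{k-1}$ and $P^k$ share the root $e$. By \eqref{swap}, $\delta_k=1$ whenever $U_k$ is even. If $\bar b_{23}\neq0$ then $U_1=(\bar Q_2\oplus\bar Q_3)^\perp$ is even, so $\delta_1\bar b_{23}=\bar b_{23}$. Similarly $b_{12}\delta_3=b_{12}$. The function $\delta_2=1+\Arf(Q_1)+\Arf(\bar Q_3)$ is negligible. Hence $f'(z)=x(\bar z)+x(z)$, which is zero by Lemma \ref{indep}.

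Suppose that $q(e)=0$. Then all $P^k$ are even and the projection is an isometry. So $L'$ is even, and up to negligible functions we may replace $\bar b_{ij}$ by $b_{ij}$. The space $U_k$ is even exactly when $Q_k$ is. In that case the roots $\rho(Q_k)$ and $\rho(\bar Q_k)$ are orthogonal, and they coincide exactly when $\phi(\rho(Q_k))=0$. By \eqref{swap} we get, in all cases,
\[
\delta_k=a_0(Q_k)+\phi(\rho(Q_k)).
\]
As before $a_0(Q_1)b_{23}=b_{23}$ and $b_{12}a_0(Q_3)=b_{12}$, and $a_0(Q_2)$ is negligible. What remains of $f'$ is the function of Lemma \ref{three}, so $f'(z)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identities}(2)]
By Lemma \ref{indep}, $x$ and $x^2$ lie in $\cB'$. So it suffices to show that $x^2$ vanishes on even spaces. The element $y_i=a_ib+ba_i$ is supported on spaces of Arf invariant $i$, and $x=y_0+y_1$. The even part of $x^2$ is therefore $y_0^2+y_1^2$. Using (1) and $a_0^2=a_1^2$, we find
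\[
y_0^2+y_1^2=\sum_i\bigl(a_iba_ib+ba_iba_i+ba_i^2b+a_ib^2a_i\bigr)=b^3+b^3+\sum_{i,j}a_ia_j\,b\,a_ja_i .
\]
In the last sum the terms with $i=j$ cancel, because $a_0^2=a_1^2$. The other two cancel because $a_0a_1=a_1a_0$. Hence $x^2=0$.
\end{proof}

\end{document}
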